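# Tensor products of arbitrary finite 2-representations of Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Webster categorified tensor products of irreducible highest weight modules. We construct a tensor product of any two graded 2-representations whose weight categories are module categories of finite-dimensional algebras, for any symmetrizable Kac–Moody algebra. The product is an exact category with an action of the whole Kac–Moody 2-category. When its weight spaces have finite rank, it is governed by finite-dimensional standardly stratified algebras. Iterating the construction on irreducibles gives Webster's categories. In finite type it answers an existence question of Losev and Webster.

## 1. Introduction

Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra and $\mathbf m=(\lambda_1,\dots,\lambda_\ell)$ a list of dominant weights. The main theorem of Webster [W1, Theorem A], published in [W2], says that the module category $\mathcal V^{\mathbf m}$ of a diagram algebra $T^{\mathbf m}$ is a 2-representation categorifying $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_\ell}$. We write $\mathcal L(\lambda)=\mathcal V^{(\lambda)}$. This case was also proved by Kang and Kashiwara [KK].

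**Previous work.** Losev and Webster [LW] characterized $\mathcal V^{\mathbf m}$ axiomatically. Webster [W3, W4] allowed lowest weight factors. For $\mathfrak{sl}_2$, Verma factors were treated in [LNV, DN]. These constructions start from a list of weights.

Less is known when the factors are arbitrary 2-representations.

- Losev and Webster give axioms for such a product in the last remark of [LW, §3.2], and say that they can prove neither existence nor uniqueness.
- McMillan [Mc1, Mc2] constructed an abelian product for $\mathfrak{sl}_2$ when one factor is an equivariant $\mathcal L(1)$ and the dots act freely on the other.
- Manion and Rouquier [MR] treated $\mathfrak{gl}(1|1)^+$.
- Rouquier has announced a general product of $A_\infty$-categories (see [Mc2, §1.1]). Aganagic [Ag, §9.10] announces a monoidal structure coming from a geometric coproduct on the positive half.
- Miemietz and Torzewska [MT] give an abstract framework for 2-categories with a comonoidal structure, applied to categorified groups.

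Call a graded 2-representation $\mathcal C=\bigoplus\mathcal C_\mu$ *finite* if each $\mathcal C_\mu$ is the category of finite-dimensional graded modules over a finite-dimensional graded algebra $C_\mu$ whose simple modules are absolutely simple. There is no condition on the set of weights. For two of these, put
$$\mathcal A=\mathcal C\boxtimes\mathcal D=\bigoplus_{\mu,\nu}\mathcal A_{\mu,\nu},\qquad \mathcal A_{\mu,\nu}=(C_\mu\otimes D_\nu)\text{-gmod}.$$

**Theorem.** *Let $\mathcal C,\mathcal D$ be finite 2-representations of $\mathfrak g$.*

**(a)** *The exact category $\mathcal T=\mathcal T(\mathcal C,\mathcal D)$ of Definition 3.1 is a 2-representation with exact functors $E_i,F_i$. Exact morphisms of 2-representations in either variable induce morphisms of these 2-representations.*

**(b)** *There is an exact functor $\Delta:\mathcal A\to\mathcal T$, and every object of $\mathcal T$ has a finite filtration by objects $\Delta X$. For $X\in\mathcal A_{\mu,\nu}$ there are exact sequences, up to grading shifts,*
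$$0\to\Delta(1\boxtimes E_i)X\to E_i\Delta X\to\Delta(E_i\boxtimes1)X\to0,$$
$$0\to\Delta(F_i\boxtimes1)X\to F_i\Delta X\to\Delta(1\boxtimes F_i)X\to0.$$
*The functor $\Delta$ induces an isomorphism $K_0(\mathcal C)\otimes K_0(\mathcal D)\cong K_0(\mathcal T)$ of $U_q(\mathfrak g)$-modules.*

**(c)** *Suppose that for each $\omega$ only finitely many $\mathcal A_{\mu,\nu}$ with $\mu+\nu=\omega$ are nonzero. Then $\mathcal T$ determines a finite 2-representation $\mathcal C\otimes\mathcal D=\bigoplus_\omega T_\omega\text{-gmod}$. The algebra $T_\omega$ is standardly stratified in the sense of [CPS], with strata $C_\mu\otimes D_\nu$. The Grothendieck group of projectives of $\mathcal C\otimes\mathcal D$ is the tensor product of those of $\mathcal C$ and $\mathcal D$.*

**(d)** *There is an equivalence of 2-representations $\mathcal V^{\mathbf m}\otimes\mathcal L(\lambda)\simeq\mathcal V^{\mathbf m,\lambda}$.*

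**(e)** *Suppose $\mathfrak g$ has finite type and $\mathcal C,\mathcal D$ have finitely many weights. Then $\mathcal T$ embeds fully and exactly in $\mathcal C\otimes\mathcal D$, and $\Delta$ is the standardization functor. Hence $\mathcal C\otimes\mathcal D$ satisfies the axioms (TPC1′)–(TPC3′) of [LW].*

By (d), Webster's theorem is the case of (c) in which one repeatedly tensors irreducibles. We use his theorem in the proof, although (a), (b), (c) and (e) need it only for two factors and $\mathfrak{sl}_2$.

We do not prove associativity or uniqueness, and we do not compare our product with those of McMillan and Rouquier. In infinite type we do not claim that standardization is exact on the abelian category in (c).

**Sources of ideas.** Describing an object of the product as an object of $\mathcal C\boxtimes\mathcal D$ with extra data relating the two actions is Rouquier's idea (see [MR, Mc1]). Section 3 uses the shuffle filtration of [KL] and a form of the relation between induction and coinduction in [LV]. Proposition 4.1 is modelled on the exact sequence of [KK]. The reduction to highest weight objects follows [CR], and the construction of projectives follows [DR].

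## 2. Conventions and quoted results

Fix a field $\Bbbk$, a finite index set $I$ and linearly independent simple roots $\alpha_i$. Write $\mu^i=\langle h_i,\mu\rangle$, $c_{ij}=\langle h_i,\alpha_j\rangle$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$.

Fix the usual homogeneous polynomials $Q_{ij}(y,z)=Q_{ji}(z,y)$, with $Q_{ii}=0$. For $i\ne j$, the leading term of $Q_{ij}$ in $y$ is $t_{ij}y^{-c_{ij}}$ with $t_{ij}\in\Bbbk^\times$. It is convenient to put $t_{ii}=-1$.

Let $\mathcal H$ be the graded quiver Hecke monoidal category. Its objects are words $u$ in $I$, and $|u|$ denotes the sum of the corresponding simple roots. Its morphisms are generated by dots $x_k$ and crossings $\tau_k$. On the words $ij$ and $ijk$ the relations are
$$x_1\tau_1-\tau_1x_2=\tau_1x_1-x_2\tau_1=\delta_{ij},\qquad \tau_1^2=Q_{ij}(x_1,x_2),$$
$$\tau_1\tau_2\tau_1-\tau_2\tau_1\tau_2=\delta_{ik}\frac{Q_{ij}(x_1,x_2)-Q_{ij}(x_3,x_2)}{x_1-x_3}.\tag{2.1}$$

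A *2-representation* is a graded additive category $\bigoplus\mathcal C_\mu$ with an action of $\mathcal H$ by functors $E_i:\mathcal C_\mu\to\mathcal C_{\mu+\alpha_i}$, subject to the following conditions. Each $E_i$ has a right adjoint $F_i$, with unit $\eta$ and counit $\varepsilon$. The mate $\sigma:E_jF_i\to F_iE_j$ of $\tau$ is invertible for $i\ne j$. Finally, on $\mathcal C_\mu$, with $m=\mu^i$, the following map is invertible:
$$\rho=(\sigma,\varepsilon,\varepsilon x,\dots,\varepsilon x^{m-1}):E_iF_i\to F_iE_i\oplus1^{\oplus m}\quad(m\ge0),$$
$$\rho=(\sigma,\eta,x\eta,\dots,x^{-m-1}\eta):E_iF_i\oplus1^{\oplus -m}\to F_iE_i\quad(m\le0).$$

A *morphism* is a graded, weight-preserving, $\mathcal H$-equivariant functor $f$ for which the mates $fF_i\to F_if$ are invertible.

The shift $q$ raises degrees. Strictly, $F_i$ on $\mathcal C_\mu$ is $q_i^{\mu^i-1}$ times the right adjoint. All maps below are homogeneous, and we mostly suppress shifts until §8.

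To define $T^{\mathbf m}$, add red letters $\lambda_1,\dots,\lambda_\ell$, in this order, to the black letters $I$. Impose (2.1) with $Q_{i\lambda}=y^{\lambda^i}$. Red strands have no dots and do not cross each other, and sequences beginning with a black letter are zero. We view modules as functors on sequences and put $(E_iM)(s)=M(si)$. This is Webster's restriction functor, up to regrading the weight categories. In particular, $\mathcal L(\lambda)$ consists of the finite-dimensional functors $N$ on $\mathcal H$ with $x_1^{\lambda^i}=0$ on every $N(iw)$.

We use the following published results.

**(Q1)** [KL, R1] The space $\mathcal H(u,v)$ has a basis consisting of one reduced diagram for each colour-preserving permutation, with arbitrary numbers of dots at a chosen point of each strand.

**(Q2)** [B] A 2-representation as above is the same as an action of the 2-category of Khovanov–Lauda and Cautis–Lauda. In particular, $F_i$ is also left adjoint to $E_i$, up to shift.

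**(Q3)** [W1, Theorem A and §3.4; W2] The category $\mathcal V^{\mathbf m}$ is a finite 2-representation. The projective module of each sequence has a filtration by standard modules. A standard module is the quotient of such a projective by the diagrams whose first red–black crossing moves a black strand to the left.

**(Q4)** [R1, §5.1; R2, Theorem 4.25; W1, §1.4] Let $S\in\mathcal C_\lambda$ be a simple object of a finite 2-representation, killed by all $E_i$. Then $\lambda$ is dominant, and there is a morphism from the projectives of $\mathcal L(\lambda)$ to $\mathcal C$ taking the highest weight object to $S$. (The deformation parameters in these references have positive degree, so they vanish on $S$.)

**(Q5)** [McN] In finite type, each quiver Hecke algebra $R_\beta=\bigoplus_{|u|=|v|=\beta}\mathcal H(u,v)$ has finite global dimension.

## 3. Leibniz systems

We call $\mathcal A_{\mu,\nu}$ a *stratum*, with *first weight* $\mu$ and *second weight* $\nu$. Let $\hat{\mathcal A}\supset\mathcal A$ be the category of all graded modules. It has two commuting actions of $\mathcal H$:
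$$A_i=q_i^{\nu^i}E_i\boxtimes1,\qquad B_i=1\boxtimes E_i.$$
Let $A_i^*,B_i^*$ be the right adjoints. All these functors are exact and preserve projectives. We write $\phi^\sharp$ for the adjoint of a map $\phi$ out of $A_iY$ or $B_iY$.

We identify $A_iB_j$ with $B_jA_i$. This identification has the same degree as a crossing. Unindexed $x,\tau$ denote the natural transformations of the $A$'s or the $B$'s.

**Definition 3.1.** A *system* of weight $\omega$ is a graded linear functor $\Phi:\mathcal H\to\hat{\mathcal A}$, with $\Phi(u)$ of total weight $\omega+|u|$, together with degree zero maps
$$A_i\Phi(u)\xrightarrow{\ a\ }\Phi(iu)\xrightarrow{\ b\ }B_i\Phi(u)\tag{3.1}$$
natural in $u$. With $a^{(2)}=a\circ A_ia$ and $b^{(2)}=B_ib\circ b$, we require:

- **(A)** $x_1a=ax$ and $\tau_1a^{(2)}=a^{(2)}\tau$.
- **(B)** $bx_1=xb$ and $b^{(2)}\tau_1=\tau b^{(2)}$.
- **(C)** $ba=0$, and $b\tau_1a=B_ja\circ A_ib$ as maps $A_i\Phi(ju)\to B_j\Phi(iu)$.

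Morphisms are natural transformations commuting with $a$ and $b$. Systems form an abelian category $\mathcal M=\bigoplus_\omega\mathcal M_\omega$. Put $\operatorname{gr}\Phi=\Phi(\emptyset)$.

A *Leibniz system* is a system with $\operatorname{gr}\Phi\in\mathcal A$ for which every sequence (3.1) is short exact. These form the full subcategory $\mathcal T$. Let $\mathcal T^p\subset\mathcal T$ consist of those with $\operatorname{gr}\Phi$ projective. For these, all $\Phi(u)$ are projective.

The formula
$$(E_i\Phi)(u)=\Phi(ui)$$
defines an exact action of $\mathcal H$ on $\mathcal M$, $\mathcal T$ and $\mathcal T^p$. The main work is to construct $F_i$.

**Example.** Take $\mathfrak{sl}_2$, $\mathcal C=\mathcal D=\mathcal L(1)$ and $\omega=0$. A Leibniz system is a $\Bbbk[x]$-module $\Phi(i)$ with a subspace lying between $\operatorname{im}x$ and $\ker x$. Up to shift there are three indecomposables. They correspond to the two Verma modules and the big projective in a regular block of category $\mathcal O$.

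Let $\mathcal M_a$ be the category of *$a$-systems*: functors with only the maps $a$, satisfying (A). Define $\mathcal M_b$ likewise, and let $\mathcal M_0$ be the category of plain functors. Let $U:\mathcal M\to\mathcal M_a$ be the forgetful functor. The functor $A_\bullet X:u\mapsto A_uX$ is an $a$-system with $a=\mathrm{id}$. Similarly, $B_\bullet X$ is a $b$-system.

For an $a$-system $\Phi$, put $\partial_i\Phi(u)=\Phi(iu)/\operatorname{im}a$.

**Lemma 3.2.** *The maps $\tau_1a:A_j\Phi(iu)\to\Phi(iju)$ make $\partial_i\Phi$ an $a$-system. The maps $x_1$ and $\tau_1$ induce morphisms of $a$-systems $\partial_i\Phi\to\partial_i\Phi$ and $\partial_j\partial_i\Phi\to\partial_i\partial_j\Phi$.*

*Proof.* The map $\tau_1a$ descends to the quotients because $\tau_1a^{(2)}=a^{(2)}\tau$. The image of $a$ is stable under dots. The kernel of $\Phi(iju)\to\partial_j\partial_i\Phi(u)$ is $\operatorname{im}a+\tau_1\operatorname{im}a$, and $\tau_1$ respects these kernels because $\tau_1^2$ is a polynomial in dots.

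Each remaining identity is a dot-slide or braid relation from (2.1), precomposed with $a$ or $a^{(2)}$. Its error term is a polynomial in dots, so it lands in $\operatorname{im}a$ and vanishes in the quotient. ∎

For $w=i_1\cdots i_n$, put $\partial_w=\partial_{i_n}\cdots\partial_{i_1}$. Then $\partial_w\Phi(u)$ is a quotient of $\Phi(wu)$, and $\partial_w\Phi$ is functorial in $w\in\mathcal H$. Condition (C) says exactly that $b$ induces a morphism of $a$-systems $\partial_i\Phi\to B_i\Phi$.

For $N\in\mathcal M_0$, define
$$\operatorname{Ind}N(u)=\int^{v,w}\mathcal H(vw,u)\otimes A_vN(w).$$
This is the usual induction for quiver Hecke algebras. By (Q1) it is a finite direct sum of objects $A_vN(w)$, one for each way of writing $u$ as a shuffle of $v$ and $w$. Adding a strand on the left makes $\operatorname{Ind}N$ an $a$-system.

**Lemma 3.3.**

1. *$\operatorname{Ind}$ is exact and left adjoint to $\mathcal M_a\to\mathcal M_0$. On $\operatorname{Ind}N$ the maps $a$ are injective, and $\partial_i\operatorname{Ind}N=\operatorname{Ind}(N(i-))$.*
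2. *$\operatorname{Ind}$ lifts to an exact left adjoint of $\mathcal M\to\mathcal M_b$.*
3. *$U$ has an exact right adjoint $\operatorname{Coind}$.*

*Proof.* (1) By (A), iterating $a$ gives maps $A_v\Phi(w)\to\Phi(vw)$ natural in $v$ and $w$. This gives the adjunction. Exactness follows from the shuffle decomposition.

The map $a$ includes the shuffles whose first letter comes from $v$. The canonical map $\operatorname{Ind}(N(i-))\to\partial_i\operatorname{Ind}N$ identifies its source with the remaining shuffles.

(2) If $N$ is a $b$-system, define $b$ on $\operatorname{Ind}N$ by
$$\partial_i\operatorname{Ind}N=\operatorname{Ind}(N(i-))\to\operatorname{Ind}(B_iN)=B_i\operatorname{Ind}N.$$
Then (C) holds. By Lemma 3.2, each identity in (B) compares two morphisms of $a$-systems out of $\operatorname{Ind}(N(i-))$ or $\operatorname{Ind}(N(ij-))$. They agree on $N$, so they agree. For the same reason, an $a$-morphism from $\operatorname{Ind}N$ to a system commutes with $b$ exactly when its restriction to $N$ does.

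(3) Reflecting diagrams top to bottom identifies $\mathcal H$ with $\mathcal H^{op}$. Conditions (A)–(C) are invariant under passing to opposite categories and exchanging $(A,a)$ with $(B,b)$. The proofs of (1) and (2) work in any abelian category with two commuting exact actions, so they dualize. ∎

Put $\Delta X=\operatorname{Ind}(B_\bullet X)$. This is an exact functor $\mathcal A\to\mathcal T$ with $\operatorname{gr}\Delta X=X$.

**Lemma 3.4.**

1. *$\mathcal T$ is closed under extensions in $\mathcal M$. A morphism in $\mathcal T$ that is injective (surjective) on $\operatorname{gr}$ is injective (surjective), and its cokernel (kernel) lies in $\mathcal T$.*
2. *Each $\Phi\in\mathcal T$ has a filtration with quotients $\Delta((\operatorname{gr}\Phi)_{\mu,\nu})$, with smaller first weights at the bottom.*
3. *$\Delta X\cong\operatorname{Coind}(A_\bullet X)$, and*
$$\operatorname{Ext}^k_{\mathcal M}(\Delta X,\Delta X')=\operatorname{Ext}^k_{\mathcal M_0}(B_\bullet X,A_\bullet X').\tag{3.2}$$

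*Proof.* (1) Closure under extensions follows from the long exact homology sequence of the complexes (3.1). The other statements follow from the snake lemma, by induction on word length.

(2) Let $\mu$ be a minimal first weight in $\operatorname{gr}\Phi$, and let $X$ be the corresponding summand. By induction, $A_i\Phi(u)$ has no summand of first weight $\mu$. So the part of $\Phi$ of first weight $\mu$ is the $b$-system $B_\bullet X$. Lemma 3.3(2) gives a map $\Delta X\to\Phi$. Now apply (1) and induct on the number of strata.

(3) The system $\operatorname{Coind}(A_\bullet X)$ is Leibniz, with value $X$ at $\emptyset$. Applying (2) one stratum at a time identifies it with $\Delta X$. Formula (3.2) follows from the adjunctions between exact functors in Lemma 3.3. ∎

Part (1) makes $\mathcal T$ and $\mathcal T^p$ exact categories. For $X$ in one stratum, part (2) gives
$$0\to\Delta B_iX\to E_i\Delta X\to\Delta A_iX\to0.\tag{3.3}$$
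The counit $\mathrm{pr}:\Delta X(u)\to A_uX$ is the projection onto the summand with the same second weight as $X$.

## 4. The key exact sequence

Fix $i$ and write $A=A_i$. For a word $u$ of length $n$, let $\psi_u=\tau_n\cdots\tau_1:iu\to ui$. Let $u\setminus k$ be $u$ with its $k$th letter deleted.

For projective $P\in\hat{\mathcal A}$, the $a$-system $\mathbb P(u,P)=\operatorname{Ind}(\mathcal H(u,-)\otimes P)$ represents $\Phi\mapsto\operatorname{Hom}(P,\Phi(u))$. These objects are projective generators of $\mathcal M_a$.

By (Q1), $\mathbb P(u,P)(t)$ is a direct sum of objects $A_vP$. They are indexed by reduced diagrams $vu\to t$ in which the strands of $v$ do not cross each other, with dots on the strands of $u$. Sorting these by the origin of the last or the first strand of $t$ gives
$$E_i\mathbb P(u,P)\cong\mathbb P(u,AP)\oplus\bigoplus_{k,r}\mathbb P(u\setminus k,P),\qquad \partial_i\mathbb P(u,P)\cong\bigoplus_{k,r}\mathbb P(u\setminus k,P).\tag{4.1}$$
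Here $u_k=i$ and $r\ge0$. The generators of the summands are $\psi_ua$ and $\tau_{n-1}\cdots\tau_kx_k^r$ in the first formula, and $x_1^r\tau_1\cdots\tau_{k-1}$ in the second.

Thus $E_i$ and $\partial_i$ preserve projectives of $\mathcal M_a$. They also preserve colimits, so they have exact right adjoints $E_i^\dagger$ and $\partial_i^\dagger$.

**Proposition 4.1.** *For $X$ in one stratum, there is an exact sequence of $a$-systems*
$$0\to A_\bullet(A^*X)\to E_i^\dagger(A_\bullet X)\to\partial_i^\dagger(A_\bullet X)\to0.$$

*Proof.* Let $G=E_i^\dagger(A_\bullet X)$, with counit $\theta:G(ui)\to A_uX$.

**Step 1: coordinates.** By (4.1),
$$G(u)\cong A^*A_uX\oplus\prod_{k,r}A_{u\setminus k}X.$$
The first coordinate $\gamma$ is adjoint to $\gamma^\flat=\theta\psi_ua$. The coordinate $(k,r)$ is $\theta\tau_{n-1}\cdots\tau_kx_k^r$. On $G(iu)$, write $\zeta_r=\theta\psi_ux_1^r$ for the coordinate $(1,r)$. Thus $\gamma^\flat=\zeta_0a$.

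Fix $u$ and put $Y=A_uX$. The maps
$$\theta_v=\theta(1_v\otimes\psi_u):G(viu)\to A_vY$$
are natural in $v$ and commute with $a$. On $G(iu)$, $G(iju)$ and $G(iiju)$, the map $\zeta_0$ equals $\theta_\emptyset$, $\theta_j\tau_1$ and $\theta_{ij}\tau_2\tau_1$, respectively.

**Step 2: the map $a:A_jG(u)\to G(ju)$.** Its coordinate $(k+1,r)$ is $A_j$ applied to the coordinate $(k,r)$. Also
$$\gamma^\flat\circ Aa=\theta_j\tau_1a^{(2)}=A_j\gamma^\flat\circ\tau,$$
and $\zeta_ra=\gamma^\flat x^r$ when $j=i$. Hence
$$\gamma a=\sigma\circ A_j\gamma,\qquad \zeta_ra=\varepsilon x^r\circ A\gamma\quad(j=i).\tag{4.2}$$
Since $\sigma$ (for $j\ne i$) and $\rho$ are invertible in $\mathcal C$, the map $a$ is injective, and $\partial_jG=0$ for $j\ne i$. Put
$$H(Y)=A^*AY\oplus\prod_{r\ge0}Y,\qquad \pi=(\gamma,\zeta_0,\zeta_1,\dots):G(iu)\to H(Y).$$
Then $\pi$ identifies $\partial_iG(u)$ with
$$\mathcal K(Y)=\operatorname{coker}\big((\sigma,\varepsilon,\varepsilon x,\dots):AA^*Y\to H(Y)\big).$$

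**Step 3: the action of $x_1$.** We have $\zeta_rx_1=\zeta_{r+1}$ and
$$\gamma^\flat\circ Ax_1=\theta_i\tau_1x_2a=x\gamma^\flat-A\zeta_0,$$
that is, $\gamma x_1=x\gamma-\eta\zeta_0$. So $x_1$ acts on $H(Y)$.

For $r\ge0$, let $\xi_r:Y\to H(Y)$ include the $r$th factor of the product. For $r<0$, put $\xi_r=-x^{-r-1}\eta$. Then $x_1\xi_r=\xi_{r-1}$ for all $r$.

Let $m=\mu^i$, where $\mu$ is the first weight of $Y$. For either sign of $m$, invertibility of $\rho$ says that
$$\mathcal K(Y)=\prod_{r\ge m}\xi_rY.$$
Filter this by $\mathcal K^{\ge l}=\prod_{r\ge l}\xi_rY$. Let $p:\mathcal K(Y)\to Y$ be the coefficient of $\xi_m$. The map
$$(px_1^r)_{r\ge0}:\mathcal K(Y)\to\prod_{r\ge0}Y\tag{4.3}$$
is unitriangular, hence invertible.

**Step 4: the structure map of $\partial_iG$.** Let $\bar a:A_j\mathcal K(Y)\to\mathcal K(A_jY)$ be induced by $\tau_1a$. We claim that
$$\bar a\text{ is invertible},\qquad p\bar a=t_{ij}A_jp.\tag{4.4}$$

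Take $l\ge\max(0,-c_{ij})$. Let $y\in A_jG(iu)$ have vanishing coordinates $A_j\gamma$ and $A_j\zeta_r$ for $r<l$. We compute $\pi\tau_1a(y)$.

The braid relation gives
$$\gamma^\flat\circ A(\tau_1a)=\theta_{ij}\tau_2\tau_1\tau_2a^{(2)}=\tau\circ A_j\gamma^\flat\circ\tau-\theta_{ij}\frac{Q_{ij}(x_1,x_2)-Q_{ij}(x_3,x_2)}{x_1-x_3}a^{(2)}.$$
The last term involves only the $\zeta_r$ with $r<-c_{ij}$. So $\gamma\tau_1a(y)=0$.

Next, $\zeta_r\tau_1a=\theta_j\tau_1x_1^r\tau_1a$. There are two cases.

- If $j\ne i$, then $\tau_1x_1^r\tau_1=x_2^rQ_{ij}(x_2,x_1)$. So $\zeta_r\tau_1a$ is $t_{ij}A_j\zeta_{r-c_{ij}}$ plus terms factoring through $A_j\zeta_s$ with $s<r-c_{ij}$.
- If $j=i$, then $\tau_1x_1^r\tau_1=\tau_1\sum_{s+t=r-1}x_1^tx_2^s$. So
$$\zeta_r\tau_1a=\sum_{s+t=r-1}\varepsilon x^t\circ A(\gamma x_1^s).$$
By Step 3, $A(\gamma x_1^s)(y)$ is zero for $s\le l$ and equals $-A(\eta\zeta_l)(y)$ for $s=l+1$.

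In both cases, $\zeta_r\tau_1a(y)$ is zero for $r<l+c_{ij}$ and equals $t_{ij}A_j\zeta_l(y)$ for $r=l+c_{ij}$.

Thus, for large $l$, the map $\bar a$ sends $A_j\mathcal K^{\ge l}$ into $\mathcal K^{\ge l+c_{ij}}$, with leading coefficient $t_{ij}$. It commutes with $x_1$ by Lemma 3.2, and $x_1$ maps $\mathcal K^{\ge l+1}$ isomorphically onto $\mathcal K^{\ge l}$. So the same holds for all $l\ge m$. The filtration of $\mathcal K(A_jY)$ starts at $m+c_{ij}$, which proves (4.4).

**Step 5: conclusion.** By (4.4), $\partial_iG\cong A_\bullet\mathcal K(X)$. Hence $p:\mathcal K(X)\to X$ extends to a morphism $\partial_iG\to A_\bullet X$, with adjoint $G\to\partial_i^\dagger(A_\bullet X)$. Since $G(\emptyset)=A^*X$, we also have a map $A_\bullet(A^*X)\to G$. The composite is zero because $\partial_iA_\bullet=0$.

We prove exactness by induction on word length. It is clear at $\emptyset$. By (4.1),
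$$\partial_i^\dagger(A_\bullet X)(ju)=\prod_{k,r}A_{ju\setminus k}X.$$
On $aA_jG(u)\subset G(ju)$, the coordinates with $k=1$ vanish, and those with $k\ge2$ are $A_j$ applied to the coordinates at $u$. So $A_j$ of the sequence at $u$ is a subcomplex of the sequence at $ju$. The quotient complex is zero if $j\ne i$. If $j=i$, it is $A_u$ applied to the isomorphism (4.3). ∎

## 5. The functors $F_i$

**Proposition 5.1.** *The functor $E_i$ on $\mathcal T$ has an exact right adjoint $F_i$, and*
$$\operatorname{Ext}^k_{\mathcal M}(E_i\Phi,\Psi)=\operatorname{Ext}^k_{\mathcal M}(\Phi,F_i\Psi)\quad\text{for all }k.$$
*For $X$ in one stratum there is an exact sequence*
$$0\to\Delta A_i^*X\to F_i\Delta X\to\Delta B_i^*X\to0.\tag{5.1}$$
*In particular, $F_i$ preserves $\mathcal T^p$.*

*Proof.* Let $\mathbb T\subset D^b(\mathcal M)$ be the triangulated subcategory generated by $\mathcal T$. Given a triangulated functor $\Gamma$ out of $\mathbb T$, call $N$ *$\Gamma$-good* if $\operatorname{Hom}(\Gamma-,N)$ is represented on $\mathbb T$ by an object of $\mathcal T$.

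Good objects are closed under extensions. Indeed, let $N'\to N\to N''\to N'[1]$ be a triangle, and let $W',W''$ represent $N',N''$. The map $\Gamma W''\to N''\to N'[1]$ corresponds to a map $W''\to W'[1]$, and hence to an extension $W\in\mathcal T$. Complete the two counits to a morphism of triangles. By the five lemma, the resulting map $\Gamma W\to N$ shows that $W$ represents $N$.

By Lemmas 3.3 and 3.4, $A_\bullet X$ is $U$-good and is represented by $\Delta X$.

The objects $\operatorname{Ind}N$ are acyclic for $\partial_i$, because $\operatorname{Ind}$ is exact and preserves projectives, and $\partial_i\operatorname{Ind}$ is exact. Therefore the natural map $L\partial_iU\Phi\to B_iU\Phi$ induced by $b$ is invertible for $\Phi=\Delta X'$, and hence on all of $\mathbb T$. In the derived categories we obtain
$$\operatorname{Hom}(U\Phi,\partial_i^\dagger A_\bullet X)=\operatorname{Hom}(B_iU\Phi,A_\bullet X)=\operatorname{Hom}(U\Phi,A_\bullet B_i^*X).$$
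So $\partial_i^\dagger A_\bullet X$ is $U$-good and is represented by $\Delta B_i^*X$.

By Proposition 4.1, $G=E_i^\dagger A_\bullet X$ is $U$-good and is represented by an extension of the form (5.1). Moreover,
$$\operatorname{Hom}(E_i\Phi,\Delta X)=\operatorname{Hom}(E_iU\Phi,A_\bullet X)=\operatorname{Hom}(U\Phi,G).$$
Thus $\Delta X$ is $E_i$-good. By Lemma 3.4(2), so is every object of $\mathcal T$. The extension argument above also shows that the resulting right adjoint is exact. ∎

We need a formula for this adjunction. Let $W\in\mathcal T$ and $e:E_iW\to\Delta X$, with $X$ in one stratum. Put $e_u=\mathrm{pr}\circ e(u):W(ui)\to A_uX$, and let $g:UW\to G$ be adjoint to $(e_u)$. Define
$$e^A=e_\emptyset a:A_iW(\emptyset)\to X,$$
$$e^H=\big((e_i\tau_1a)^\sharp,\ e_\emptyset,\ e_\emptyset x_1,\ e_\emptyset x_1^2,\dots\big):W(i)\to H(X).$$
Then $(e^A)^\sharp=\gamma g$ and $e^H=\pi g$. Since $pe^H$ kills $\operatorname{im}a$, there is a unique map $e^B:B_iW(\emptyset)\to X$ with $e^Bb=pe^H$.

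**Lemma 5.2.** *The map $W\to F_i\Delta X$ adjoint to $e$ induces on $\operatorname{gr}$ the map*
$$\big((e^A)^\sharp,(e^B)^\sharp\big):W(\emptyset)\to A_i^*X\oplus B_i^*X.$$

*Proof.* By construction, the counits give a morphism from $U$ of (5.1) to the sequence of Proposition 4.1. At $\emptyset$, the middle counit is a retraction onto $G(\emptyset)=A_i^*X$. This splits $\operatorname{gr}$ of (5.1) and gives the first component.

The composite $W\to\Delta B_i^*X$ corresponds to $B_iUW\cong\partial_iUW\to\partial_iG\to A_\bullet X$. Its value at $\emptyset$ is $e^B$. ∎

**Corollary 5.3.** *Each of the following functors commutes with $\Delta$ and the $\mathcal H$-action, and its mate for $F_i$ is invertible.*

1. *The functor on $\mathcal T$ induced by a pair of exact morphisms.*
2. *The functor $\mathcal T^p(\mathcal C',\mathcal D')\to\mathcal T(\mathcal C,\mathcal D)$ induced by morphisms from the projectives of $\mathcal C',\mathcal D'$ to $\mathcal C,\mathcal D$.*
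3. *Restriction of systems to words in the single letter $i$.*

*Proof.* In (1) and (2), apply the external product of the morphisms to each $\Phi(u)$. The sequences (3.1) stay exact; in (2) this is because they split. The shuffle decomposition shows that all three functors commute with $\Delta$.

The formulas for $e^A$ and $e^B$ involve only colour $i$. They are built from $a,b,x,\tau,\eta,\varepsilon$ and the entries of $\rho^{-1}$, with finitely many nonzero terms. So the three functors preserve them. By Lemma 5.2, the mate is invertible on every $\Delta X$. It is then invertible everywhere by Lemma 3.4(2). ∎

## 6. Webster's categories

In this section $\mathcal C=\mathcal V^{\mathbf m}$, $\mathcal D=\mathcal L(\lambda)$ and $\mathcal V=\mathcal V^{\mathbf m,\lambda}$.

**Proposition 6.1.** *There is an exact, fully faithful, $\mathcal H$-equivariant functor $K:\mathcal T\to\mathcal V$. Its essential image contains the projectives, and the mates $KF_i\to F_iK$ are invertible.*

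*Proof.* **Two descriptions.** An object $X\in\mathcal A$ is a functor $w\mapsto X[w]$ from $\mathcal H$ to $\mathcal C$ with $x_1^{\lambda^i}=0$ on $X[iw]$. In these terms, $(B_iX)[w]=X[wi]$.

For $M\in\mathcal V$, let $M(u)\in\mathcal C$ be its restriction to the sequences ending in $\lambda u$. Crossing the last red strand gives maps
$$a:A_iM(u)\to M(iu),\qquad a':M(iu)\to A_iM(u).$$
A module is the same as a finite-dimensional functor $u\mapsto M(u)$ with such natural maps, subject to the local relations at that strand. These say that $a$ satisfies (A), that $a'$ satisfies (B) with $A$ in place of $B$, and that
$$aa'=x_1^{\lambda^i},\qquad a'a=x^{\lambda^i},$$
$$a'\tau_1a-A_ja\circ\tau\circ A_ia'=\delta_{ij}\sum_{r+s=\lambda^i-1}x^r\circ A_ix_1^s\quad\text{on }A_iM(ju).\tag{6.1}$$

**Definition of $K$.** For $\Phi\in\mathcal T$, put $M(u)=\Phi(u)[\emptyset]$. The map $a:A_iM(u)\to M(iu)$ is injective, and its cokernel $\Phi(u)[i]$ is killed by $x_1^{\lambda^i}$. So there is a unique $a'$ with $aa'=x_1^{\lambda^i}$.

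The other relations can be checked after composing with the injective maps $a$ or $a^{(2)}$. The relations involving only dots are immediate. The crossing relation for $a'$ holds because the product of $\lambda^i$ dots on the $i$-strand and $\lambda^j$ dots on the $j$-strand commutes with their crossing. Relation (6.1) becomes
$$(x_1^{\lambda^j}\tau_1-\tau_1x_2^{\lambda^j})a=\delta_{ij}\sum_{r+s=\lambda^i-1}x_1^rx_2^sa,$$
which follows from (2.1). Put $K\Phi=M$. This functor is exact and $\mathcal H$-equivariant.

**Full faithfulness.** For $M\in\mathcal V$, define $JM(u)[w]=\partial_wM(u)$. The cyclotomic relation holds because $x_1^{\lambda^i}=aa'$. Take for $a$ the structure map of $\partial_wM$, and for $b$ the projection $\partial_wM(iu)\to\partial_{wi}M(u)$. By Lemma 3.2, $JM$ is a system. The functor $J$ is right exact.

For $\Phi\in\mathcal T$, the maps $b$ give isomorphisms $\partial_w\Phi\cong B_w\Phi$. Evaluating at $[\emptyset]$ gives $JK\Phi\cong\Phi$. Since $J\phi$ restricts to $\phi$ at $[\emptyset]$, the functor $K$ is fully faithful.

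Its essential image consists of the modules $M$ for which $a$ is injective on every $\partial_wM$. This class is closed under summands. By the snake lemma it is also closed under extensions.

**Projectives.** Let $\mathcal V_n$ consist of the modules vanishing at all words $u$ of length less than $n$. The length $n$ part $M_n$ of such a module is an object of $\mathcal A$. If $X\in\mathcal A$ is supported on words of length $n$, then $K\Delta X=\operatorname{Ind}(X[-])$ as an $a$-system.

Every $a$-morphism from $K\Delta X$ to $M\in\mathcal V_n$ commutes with $a'$. In length $n$ this holds because $a'=0$. In greater length, $K\Delta X$ is spanned by the images of the maps $\tau_k\cdots\tau_1a$ with $k\ge0$. The relations $a'a=x^{\lambda^i}$ and (6.1) then reduce the assertion to shorter words. Hence
$$\operatorname{Hom}(K\Delta X,M)=\operatorname{Hom}(X,M_n).$$

Consider a standard module whose sequence has $n$ black letters after $\lambda$. It lies in $\mathcal V_n$, by straightening diagrams [W1, §§2.3, 3.1]. Within $\mathcal V_n$, its generator and its relations all lie in length $n$. By the displayed adjunction and exactness of $K\Delta$, it has the form $K\Delta X$. By (Q3), all projectives lie in the image of $K$.

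**The mates.** If $K\Phi$ is projective, then so is $F_iK\Phi$, which therefore lies in the image of $K$. By full faithfulness, $KF_i\Phi\to F_iK\Phi$ is invertible for such $\Phi$. Since $J$ is right exact, every object of $\mathcal T$ has a presentation by such objects. Both functors are exact, so the mate is invertible everywhere. ∎

## 7. Proof of part (a)

Let $\mathcal C,\mathcal D$ again be arbitrary. By exactness and Lemma 3.4(2), it suffices to show that $\rho$, and $\sigma$ for $i\ne j$, are invertible on $\Delta X$ with $X$ in one stratum. Functoriality then follows from Corollary 5.3(1).

### 7.1. The maps $\rho$

Restriction to one colour preserves $\operatorname{gr}$, so it reflects isomorphisms. By Corollary 5.3(3) we may assume $I=\{i\}$.

Let $L\in\mathcal C$ be simple. For degree reasons, $x^N=0$ on $E_iL$ for some $N$. Then $E_i^{N+1}L=0$, because the cyclotomic nilHecke algebra of level $N$ on $N+1$ strands is zero.

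Choose $n$ maximal with $E_i^nL\ne0$. Let $S$ be a simple submodule of $E_i^nL$ and $S'$ a simple quotient. Both are killed by $E_i$. By biadjunction, $L$ is a quotient of $F_i^nS$ and a submodule of $F_i^nS'$. The same argument applies in $\mathcal D$.

By (Q4), every simple object of $\mathcal A$ is therefore a quotient of an object $f(P)$ and a submodule of another such object. Here $P$ is projective in some $\mathcal L(\lambda)\boxtimes\mathcal L(\lambda')$, and $f$ is an external product of morphisms.

By Proposition 6.1 and (Q3), $\rho$ is invertible on $\Delta P$. By Corollary 5.3(2), it is invertible on $\Delta f(P)$.

Now $\rho\Delta$ is a natural transformation between exact functors on $\mathcal A$. It is thus surjective on quotients of $f(P)$ and injective on submodules of $f(P)$. So it is invertible on simple objects, and hence on all objects.

### 7.2. The maps $\sigma$ for $j\ne i$

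Let $W=F_i\Delta X$, with counit $e$ and associated map $g:UW\to G$. The map $\sigma:E_jW\to F_iE_j\Delta X$ is adjoint to $E_je\circ\tau$. By (3.3), its target fits into an exact sequence
$$0\to F_i\Delta B_jX\to F_iE_j\Delta X\to F_i\Delta A_jX\to0.$$

**The quotient.** The composite $E_jW\to F_i\Delta A_jX$ is adjoint to a map $e'$ with $e'_u=e_{uj}\circ(1_u\otimes\tau)$. From the definitions, $(e'^A)^\sharp=\gamma g$ on $W(j)$, and $e'^H=\pi g$ on $W(ij)$. By (4.2),
$$(e'^A)^\sharp\circ a=\sigma\circ A_j(e^A)^\sharp.$$
By (C) and (4.4),
$$e'^B\circ B_ia\circ A_jb=e'^Bb\tau_1a=p\pi\tau_1a\circ A_jg=t_{ij}A_j(e^Bb).$$
Since $b$ is surjective, $(e'^B)^\sharp\circ a=t_{ij}A_j(e^B)^\sharp$.

By Lemma 5.2, the composite $A_jW(\emptyset)\xrightarrow{a}W(j)\to\operatorname{gr}F_i\Delta A_jX$ is invertible. So $E_jW\to F_i\Delta A_jX$ is surjective, its kernel $V$ lies in $\mathcal T$, and $b:V(\emptyset)\to B_jW(\emptyset)$ is invertible.

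**The submodule.** It remains to show that the induced map $V\to F_i\Delta B_jX$ is invertible. Let $e''$ be its adjoint.

For any system $\Phi$ and $u=i^n$, put
$$\chi_u=b\tau_1\cdots\tau_n:\Phi(uj)\to B_j\Phi(u).$$
Since $j\ne i$, these maps commute with the dots and crossings of $u$. They commute with $a$ by (C). By (B),
$$B_jb\circ\chi_i=\tau\circ B_i\chi_\emptyset\circ b.$$

On $\Delta(B_jX)(u)\subset\Delta X(uj)$ we have $\mathrm{pr}=B_j\mathrm{pr}\circ\chi_u$. Indeed, both maps are the identity on the summand $A_uB_jX$ obtained by iterating $a$, and both kill the other summands for weight reasons.

Hence $e''_u=B_je_u\circ\chi_{ui}$. It follows that
$$e''^A=B_je^A\circ A_i\chi_\emptyset,\qquad e''^H=B_je^H\circ\chi_i,\qquad e''^B=B_je^B\circ\tau\circ B_i\chi_\emptyset.$$
By Lemma 5.2, the map $V\to F_i\Delta B_jX$ induces on $\operatorname{gr}$ the composite
$$(1\oplus\sigma)\circ B_j\big((e^A)^\sharp,(e^B)^\sharp\big)\circ\chi_\emptyset,$$
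where $\sigma:B_jB_i^*\to B_i^*B_j$ comes from $\mathcal D$. All three factors are invertible. This proves (a). ∎

## 8. Proofs of parts (b)–(e)

### Part (b)

The filtration is Lemma 3.4(2), and the two sequences are (3.3) and (5.1). By that lemma, $\Delta$ and $\operatorname{gr}$ induce inverse isomorphisms between $K_0(\mathcal T)$ and $K_0(\mathcal A)=K_0(\mathcal C)\otimes K_0(\mathcal D)$. The same holds for $\mathcal T^p$ and the Grothendieck groups of projectives.

We now restore the shifts. On $\mathcal A_{\mu,\nu}$,
$$A_i^*=q_i^{1-\mu^i-\nu^i}F_i\boxtimes1,\qquad B_i^*=q_i^{1-\nu^i}\,1\boxtimes F_i.$$
The map $p$ has degree $(\alpha_i,\alpha_i)\mu^i$, so the last term of (5.1) carries the shift $q_i^{-2\mu^i}$. Multiplying by the normalization $q_i^{\mu^i+\nu^i-1}$ of $F_i$, we find that the functors act by
$$E_i\otimes K_i+1\otimes E_i,\qquad F_i\otimes1+K_i^{-1}\otimes F_i,$$
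where $K_i$ acts on weight $\mu$ by $q_i^{\mu^i}$. This is a standard coproduct of $U_q(\mathfrak g)$. It differs from the one in [W1] only by grading conventions.

### Part (c)

Number the strata of total weight $\omega$ as $\mathcal A_1,\dots,\mathcal A_N$, with smaller first weights first. Let $P_k$ be the regular module of $\mathcal A_k$, and put $\Delta_k=\Delta P_k$.

In (3.2), a word $u$ contributes only if $|u|$ is the first weight of $X$ minus that of $X'$. This has three consequences.

- $\operatorname{Ext}^*_{\mathcal M}(\Delta_k,\Delta_l)=0$ unless the first weight of $l$ is at most that of $k$.
- $\operatorname{End}\Delta_k=\operatorname{End}P_k$ and $\operatorname{Ext}^{>0}_{\mathcal M}(\Delta_k,\Delta_k)=0$.
- The graded spaces $\operatorname{Hom}$ and $\operatorname{Ext}^1$ in $\mathcal T$ are finite-dimensional. Between objects $\Delta X$, they are computed between finite-dimensional modules over a finitely generated algebra.

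Start with $Y=\Delta_k$. For $l=k-1,\dots,1$ in turn, replace $Y$ by the middle term of the universal extension
$$0\to\Delta_l\otimes\operatorname{Ext}^1(Y,\Delta_l)^*\to Y'\to Y\to0.$$
After step $l$, we have $\operatorname{Ext}^1(Y',\Delta_{l'})=0$ for all $l'\ge l$. So the final object $\tilde P_k$ is projective in $\mathcal T^p$. It maps onto $\Delta_k$, with kernel filtered by shifts of objects $\Delta_l$ of strictly smaller first weight.

By induction on $k$ and the horseshoe lemma, every object of $\mathcal T^p$ has a finite resolution by summands of sums of shifts of $\tilde P=\bigoplus\tilde P_k$.

Put $T_\omega=\operatorname{End}(\tilde P)^{op}$ and $h=\operatorname{Hom}(\tilde P,-)$. Then $T_\omega$ is finite-dimensional, and $h$ is exact and fully faithful on $\mathcal T^p$. It identifies the projectives of $\mathcal T^p$ with the projective $T_\omega$-modules.

For $l<k$ we have $\operatorname{Hom}(\tilde P_l,\Delta_k)=0$. So $h\Delta_k$ is the quotient of $h\tilde P_k$ by the trace of the $h\tilde P_l$ with $l<k$. Together with the filtrations of the $\tilde P_k$, this shows that $T_\omega$ is standardly stratified, with strata $\operatorname{End}(\Delta_k)^{op}=C_\mu\otimes D_\nu$. In particular, its simple modules are absolutely simple.

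By (a) and (Q2), $E_i$ and $F_i$ are exact and biadjoint on $\mathcal T^p$, so they preserve its projectives. The action on projectives extends to all finite-dimensional modules by right exactness. The finite resolutions identify the Grothendieck group of projectives with $K_0(\mathcal T^p)$, which was computed in (b).

### Part (d)

Use the notation of §6, and let $v$ be the highest weight object of $\mathcal L(\lambda)$. For projective $P\in\mathcal C$, the module $K\Delta(P\boxtimes v)$ represents $M\mapsto\operatorname{Hom}(P,M(\emptyset))$. Hence every projective of $\mathcal V$ is a summand of a sum of modules obtained from these by applying functors $F_i$.

By Propositions 5.1 and 6.1, $J$ therefore takes projectives into $\mathcal T^p$. Their images are projective in $\mathcal T$, because $K$ is exact and fully faithful. Every object of $\mathcal T$ is a quotient of one of them.

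So $K$ is an equivalence of 2-representations from the projectives of $\mathcal T^p$ to those of $\mathcal V$. This proves (d).

### Part (e)

We first show that
$$\operatorname{Ext}^{>0}_{\mathcal M}(\tilde P,\Phi)=0\quad\text{for all }\Phi\in\mathcal T.\tag{8.1}$$

These groups vanish above a fixed degree. To see this, use (3.2) with $X$ projective. The relevant part $M$ of $B_\bullet X$ is a module over $R_\beta\otimes\Lambda$, where $\Lambda$ is the algebra of a stratum, and $M$ is projective over $\Lambda$. For simple modules $L$ and $L'$ we thus have
$$\operatorname{Ext}^d_{R_\beta\otimes\Lambda}(M,L\boxtimes L')=\operatorname{Ext}^d_{R_\beta}(L'^*\otimes_\Lambda M,L),$$
and (Q5) applies.

We prove (8.1) for $\Phi\in\Delta(\mathcal A_k)$ by descending induction on $k$. Suppose it fails for $k$, and let $d>0$ be maximal such that
$$\mathcal E=\operatorname{Ext}^d_{\mathcal M}(\tilde P,\Delta(-))$$
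is nonzero on $\mathcal A_k$. Then $\mathcal E$ preserves surjections, and it is nonzero on some simple object $L$.

If $d=1$, then $\mathcal E$ vanishes on projectives, a contradiction.

Suppose $d\ge2$. Choose a longest word $u$ with $X=A_uL\ne0$. Then all $A_i$ kill $X$, and $A_u^*X$ maps onto $L$ by (Q2). The functor $A_\bullet X$ is supported at the empty word, so (3.2) gives $\operatorname{Ext}^{>0}_{\mathcal M}(\mathcal T^p,\Delta X)=0$.

Let $F_u$ be the right adjoint of $E_u$. By Proposition 5.1, $\operatorname{Ext}^{>0}_{\mathcal M}(\tilde P,F_u\Delta X)=0$. Iterating (5.1) gives an exact sequence
$$0\to\Delta A_u^*X\to F_u\Delta X\to Z\to0,$$
where $Z$ involves only strata $l>k$. By induction, $\operatorname{Ext}^{d-1}_{\mathcal M}(\tilde P,Z)=0$. Hence $\mathcal E(A_u^*X)=0$, and so $\mathcal E(L)=0$. This contradiction proves (8.1).

Thus $\tilde P$ is projective in all of $\mathcal T$. Every object of $\mathcal T$ is a quotient of a sum of its shifts, since this holds for each $\Delta X$. So $h$ is exact and fully faithful on $\mathcal T$. It commutes with $E_i$ and $F_i$, because it does so on projectives.

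On $\mathcal A_k$, the exact functor $h\Delta$ agrees on projectives with the standardization functor $h\Delta_k\otimes_{C_\mu\otimes D_\nu}-$, so the two coincide. Standardization is therefore exact, as [LW] requires.

The three axioms of [LW] ask that the strata be ordered by reverse dominance of first weights, that their sum be $\mathcal C\boxtimes\mathcal D$, and that the two exact sequences in (b) hold. All three have been proved. ∎
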